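\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HS}{HS}

\title{Universal inequalities for the spectrum\\ of $\RCD(K,\infty)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the eigenvalues of the Laplacian on an $\RCD(K,\infty)$-space of finite measure satisfy
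$\lambda_{k+1}\le 4\lambda_k-\frac32K$ for every $k\ge1$, and that neither constant can be improved.
For $K=0$ this settles a conjecture of Funano--Shioya with the sharp constant.
It gives a Payne--P\'olya--Weinberger inequality for closed manifolds of nonnegative Ricci curvature
and for the Neumann problem on convex domains, in all dimensions.
For these spaces we also show that $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$, with a universal constant $C$.
The first inequality is obtained by reading the Bochner inequality as a moment inequality
for the spectral measure of the square of an eigenfunction.
The second relies on needle decompositions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sc:intro}

The condition $\RCD(K,\infty)$ of \cite{AGS2} expresses the bound $\Ric\ge K$ for a metric measure space,
with no restriction on the dimension.
It covers complete weighted Riemannian manifolds with $\Ric+\Hess V\ge K$,
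convex domains (with $K=0$ and the Neumann Laplacian), and many singular or infinite-dimensional spaces.
Throughout the article $(X,d,\fm)$ is such a space with $\fm(X)=1$.
We write
\[ 0=\lambda_0\le\lambda_1\le\lambda_2\le\cdots,\qquad \lambda_\infty:=\lim_{k\to\infty}\lambda_k\in[0,\infty] \]
for the min-max values of $-\Delta$.
If $K>0$, or if $X$ is a closed manifold or a bounded convex domain,
then $\lambda_\infty=\infty$ and the $\lambda_k$ are the eigenvalues counted with multiplicity.

For $K>0$ one has $\lambda_1\ge K$.
Gigli--Ketterer--Kuwada--Ohta \cite{GKKO}, extending a theorem of Cheng--Zhou \cite{CZ},
showed that equality forces $X$ to split off a Gaussian line.
In that case the eigenvalue $K$ brings with it the eigenvalues $2K,3K,\dots$.
Bertrand--Fathi \cite{BF} proved that this persists approximately when $\lambda_1$ is close to $K$.
We ask what an \emph{arbitrary} eigenvalue says about the next ones when nothing is close to being extremal.

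For the Dirichlet problem on domains in $\R^n$ the classical answer is the inequality of
Payne--P\'olya--Weinberger \cite{PPW}, which bounds the ratio of consecutive eigenvalues by $1+4/n$.
No such bound holds for general closed manifolds or for the Neumann problem,
since a dumbbell has $\lambda_1\ll\lambda_2$ (see also \cite{CdV}).
For closed weighted manifolds of nonnegative Bakry--\'Emery curvature,
Funano--Shioya \cite{FS} proved that $\lambda_k\le C_k\lambda_1$ with $C_k$ independent of the dimension.
They conjectured that $\lambda_{k+1}\le C\lambda_k$ with a universal constant $C$.
The growth of $C_k$ was reduced to an exponential one by Funano \cite{Fu1},
and to the optimal order $k^2$ by Liu \cite{Li}.
Our main theorem proves the conjecture in sharp form.

\begin{theorem}\label{th:main}
Let $(X,d,\fm)$ be an $\RCD(K,\infty)$-space with $K\in\R$ and $\fm(X)=1$. Then
\begin{equation}\label{eq:main}
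\lambda_{k+1}\le4\lambda_k-\frac32K\qquad\text{for all }k\ge1.
\end{equation}
If equality holds and $\lambda_k>0$, then $K=0$, and $|\nabla u|^2+\lambda_ku^2$ is constant
for every eigenfunction $u$ of eigenvalue $\lambda_k$.
\end{theorem}

In particular, $\lambda_{k+1}\le4\lambda_k$ on every closed manifold with $\Ric\ge0$
and for the Neumann eigenvalues of every bounded convex domain.
In both classes the constant $4$ is attained in every dimension,
and the coefficient $3/2$ in \eqref{eq:main} is optimal as well (Remark~\ref{rm:final}(a)).
For convex domains, the bound $\lambda_2\le4\lambda_1$ was proposed by Ashbaugh--Benguria \cite{AB} (see also \cite{AH}).
Sharp bounds on the lowest ratios for convex domains, including this one, were announced by Tang--Zhang \cite{TZ}.
We cite that preprint from memory and claim no novelty for that case.
For general $k$, the earlier bounds known to us depend on $k$ or on the dimension (see \cite{Li,Fu2}).

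Theorem~\ref{th:main} follows from a more precise statement, which also takes an upper dimension bound into account.
We set $1/(N-1):=0$ for $N=\infty$.

\begin{theorem}\label{th:window}
Let $(X,d,\fm)$ be an $\RCD(K,N)$-space with $K\in\R$, $N\in[2,\infty]$ and $\fm(X)=1$.
Let $\lambda$ be an eigenvalue of $-\Delta$ with $0<\lambda<\frac34\lambda_\infty$.
Then the spectrum of $-\Delta$ contains a point $\mu>\lambda$ such that
\begin{equation}\label{eq:window}
3(\mu-2\lambda)^2+\frac{(\mu-4\lambda)^2}{N-1}\le4(\lambda-K)(\mu-\lambda).
\end{equation}
\end{theorem}

Equality holds in \eqref{eq:window} for the first two distinct positive eigenvalues
of the interval, of the round sphere $\mathbb S^N$, and of the Gaussian space.
For $\lambda=K$ the inequality reduces to $\mu=2K$, as predicted by the splitting in \cite{GKKO}.
For $K=0$ it says that the spectrum meets the interval $[\frac{4N}{3N-2}\lambda,\,4\lambda]$.

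Our last result compares eigenvalues of arbitrary indices.
Here we assume that $X$ admits needle decompositions (Definition~\ref{df:needle}).
This holds for complete weighted manifolds with $\Ric+\Hess V\ge0$ by \cite{Kl}.
It also holds for all $\RCD(0,N)$-spaces with $N<\infty$, and hence for convex domains, by \cite{CM}.

\begin{theorem}\label{th:growth}
Let $(X,d,\fm)$ be an $\RCD(0,\infty)$-space with $\fm(X)=1$ which admits needle decompositions.
Then, for all $k\ge l\ge1$,
\begin{enumerate}[{\rm (i)}]
\item $\lambda_k\le C\,(k/l)^2\lambda_l$, where $C=10^{10};$
\item $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le11\,(\lambda_1\lambda_k)^{1/4}$.
\end{enumerate}
\end{theorem}

The case $l=1$ of (i) is Liu's theorem up to the constant,
and the interval shows that the exponent $2$ is optimal for every $l$.
By (ii), the ratio $\lambda_{k+1}/\lambda_k$ tends to $1$ as $\lambda_k/\lambda_1\to\infty$,
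uniformly over all these spaces.

Let us describe the proofs.
The arguments in \cite{CZ,GKKO} start from the fact that an eigenfunction $u$ of eigenvalue $K$
turns the Bochner inequality into an equality.
For other eigenvalues there is no equality to exploit.
The usual substitute is the min-max principle, but it requires test functions orthogonal
to $k$ unknown eigenfunctions, and this is where a dependence on $k$ or on the dimension tends to enter.
We instead consider the spectral measure $\nu$ of the single function $u^2$.
Since $|\nabla u|^2=\lambda u^2+\frac12\Delta(u^2)$, the Bochner inequality tested against $|\nabla u|^2$
becomes an inequality between the moments of $\nu$ of order at most three.
Together with the eigenvalue equation, it says that a certain cubic polynomial has nonpositive $\nu$-integral.
This polynomial is positive on $(0,\infty)$ outside the set described by \eqref{eq:window},
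so $\nu$ must charge that set.
Testing the Bochner inequality against powers of the gradient is a standard device;
what we add is its spectral interpretation.
For Theorem~\ref{th:growth} we multiply low-energy functions by periodic functions of the guiding function
of a needle decomposition.

Section~\ref{sc:prel} collects the facts we use.
In Section~\ref{sc:square} we study the square of an eigenfunction,
and in Section~\ref{sc:bochner} we prove Theorems~\ref{th:main} and \ref{th:window}.
Section~\ref{sc:needle} constructs long needles and proves Theorem~\ref{th:growth}(ii).
Section~\ref{sc:final} contains the proof of Theorem~\ref{th:growth}(i) and some remarks.

\section{Preliminaries for $\RCD$-spaces}\label{sc:prel}

We refer to \cite{AGS1,AGS2,Gi} and \cite[\S2]{GKKO} for the definitions and the calculus on $\RCD$-spaces.
We assume that $\fm$ has full support. Recall that $\RCD(K,N)$ implies $\RCD(K,\infty)$.

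\subsection{Heat flow and the Bochner inequality}

Put $\Gamma(f):=|\nabla f|^2$ for $f\in W^{1,2}(X)$.
Lipschitz functions are dense in $W^{1,2}(X)$, and a function with bounded gradient has a Lipschitz representative.
The heat semigroup $(\sH_t)_{t\ge0}$ is a contraction on every $L^p(X)$.
It satisfies $\Gamma(\sH_tf)\le\e^{-2Kt}\sH_t\Gamma(f)$ and
\begin{equation}\label{eq:reverse}
\bigg(2\int_0^t\e^{2Ks}\,ds\bigg)\Gamma(\sH_tf)\le\sH_t(f^2),\qquad f\in L^2(X),\ t>0
\end{equation}
(see \cite{AGS2,AGS3}). Hence $\||\nabla\sH_tf|\|_{L^p}\le C(K,t)\|f\|_{L^p}$ for $p\in[2,\infty]$.

The class of test functions is
\[ \bbD_\infty(X):=\{f\in D(\Delta)\cap L^\infty(X)\mid|\nabla f|\in L^\infty(X),\ \Delta f\in W^{1,2}(X)\}. \]
For $f\in\bbD_\infty(X)$ we have $\Gamma(f)\in W^{1,2}(X)\cap L^\infty(X)$ and
$\nabla\Gamma(f)=2\Hess f(\nabla f,\cdot)$.
On an $\RCD(K,N)$-space the improved Bochner inequality
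\begin{multline}\label{eq:bochner}
-\int_X\Big(\frac12\langle\nabla\Gamma(f),\nabla\phi\rangle+\phi\langle\nabla f,\nabla\Delta f\rangle\Big)d\fm\\
\ge\int_X\phi\,\big(K\Gamma(f)+|\Hess f|_{\HS}^2+R_N(f)\big)\,d\fm
\end{multline}
holds for all $f\in\bbD_\infty(X)$ and all nonnegative $\phi\in W^{1,2}(X)\cap L^\infty(X)$.
Here $R_\infty(f):=0$. For $N<\infty$ we set
\[ R_N(f):=\frac{(\tr\Hess f-\Delta f)^2}{N-n}, \]
where $n\le N$ is the local dimension of the tangent module.
Where $n=N$ one has $\tr\Hess f=\Delta f$, and $R_N(f):=0$.
See \cite{Sa} and \cite[Theorem~3.3.8]{Gi} for $N=\infty$, and \cite{Ha} for $N<\infty$.
The inequality is often stated for more regular $\phi$, and extends to the class above by heat flow mollification.

\subsection{The spectrum}

By definition,
\[ \lambda_k=\inf_{\substack{E\subset W^{1,2}(X)\\ \dim E=k+1}}\ \sup_{f\in E\setminus\{0\}}
\frac{\int_X\Gamma(f)\,d\fm}{\int_Xf^2\,d\fm}. \]
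The part of the spectrum below any level $\Lambda<\lambda_\infty$ consists of finitely many eigenvalues of finite multiplicity.
If $\lambda_k<\lambda_{k+1}$, then $\lambda_k$ is an eigenvalue and there is no spectrum in $(\lambda_k,\lambda_{k+1})$.
The kernel of $\Delta$ consists of the constants, and $\lambda_1\ge K$.

The \emph{spectral measure} of $f\in L^2(X)$ is the finite measure $\nu$, concentrated on the spectrum, such that
\[ \int_0^\infty F(s)\,\nu(ds)=\int_X\bar f\cdot F(-\Delta)f\,d\fm \]
for all bounded Borel functions $F$.
We have $f\in W^{1,2}(X)$ if and only if $\int s\,d\nu<\infty$, and then $\int s\,d\nu=\int_X|\nabla f|^2\,d\fm$.

\subsection{Needle decompositions}

This subsection is used only for Theorem~\ref{th:growth}.

\begin{definition}[Needle decompositions]\label{df:needle}
We say that $(X,d,\fm)$ \emph{admits needle decompositions} if the following holds
for every Borel set $A$ with $0<\fm(A)<1$.
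There are a $1$-Lipschitz function $r:X\to\R$ and a disintegration $\fm=\int_Q\fm_\alpha\,\fq(d\alpha)$
into probability measures carried by disjoint geodesics $X_\alpha$ such that, for $\fq$-almost every $\alpha$:
\begin{enumerate}[(a)]
\item $r$ maps $X_\alpha$ isometrically onto an interval;
\item $r_*\fm_\alpha=h_\alpha\,dt$, where $h_\alpha$ is a log-concave probability density on $\R$;
\item $\fm_\alpha(A)=\fm(A)$.
\end{enumerate}
We call $r$ the \emph{guiding function}.
\end{definition}

In the settings of \cite{Kl,CM} this is the localization theorem applied to the nowhere vanishing function $\chi_A-\fm(A)$.
A similar hypothesis is made in \cite{BF}.

We identify $X_\alpha$ with $r(X_\alpha)$, and denote by $f'$ the derivative of a Lipschitz function $f$ along the needles.
Then
\begin{equation}\label{eq:along}
|f'|\le|\nabla f|,\qquad|\nabla r|=1,\qquad\langle\nabla r,\nabla f\rangle=f'\qquad\fm\text{-almost everywhere}.
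\end{equation}
Indeed, the first relation is clear with the local Lipschitz constant in place of $|\nabla f|$.
It passes to $|\nabla f|$ because there are Lipschitz functions converging to $f$ in $L^2(X)$
whose local Lipschitz constants converge to $|\nabla f|$ in $L^2(X)$ (\cite{AGS1}).
Applying it to $r$ gives the second relation.
Applying it to $r+\varepsilon f$ and letting $\varepsilon\to0$ from both sides gives the third.

We also recall two isoperimetric facts. Let $\fm^+$ denote the lower outer Minkowski content.
Cheeger's inequality (see \cite{BH}) states that
\begin{equation}\label{eq:cheeger}
\inf\bigg\{\frac{\fm^+(S)}{\fm(S)}\ \bigg|\ 0<\fm(S)\le\frac12\bigg\}\le2\sqrt{\lambda_1}.
\end{equation}
Next, let $\mathfrak n=h\,dt$ be a log-concave probability measure on $\R$. Then
\begin{equation}\label{eq:bobkov}
\mathfrak n^+(S)\ge(\sup h)\,\mathfrak n(S)\qquad\text{whenever }\mathfrak n(S)\le\tfrac12.
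\end{equation}
This holds because half-lines are isoperimetric for $\mathfrak n$,
and the composition of $h$ with the quantile function is concave on $(0,1)$ (\cite{Bo}).

\section{First step: The square of an eigenfunction}\label{sc:square}

In this section and the next, $(X,d,\fm)$ is an $\RCD(K,N)$-space with $N\in[2,\infty]$.
We fix $u\in D(\Delta)\setminus\{0\}$ with
\[ \Delta u=-\lambda u,\qquad0<\lambda<\frac34\lambda_\infty. \]
Eigenfunctions need not be bounded when $N=\infty$, so we begin with their integrability.

\begin{lemma}[Integrability]\label{lm:L4}
We have $u,|\nabla u|\in L^4(X)$, and
\begin{equation}\label{eq:quartic}
3\int_Xu^2\,\Gamma(u)\,d\fm=\lambda\int_Xu^4\,d\fm.
\end{equation}
\end{lemma}

\begin{proof}
For $T>0$ put $u_T:=\min\{|u|,T\}$ and $v_T:=uu_T\in W^{1,2}(X)$.
Testing the eigenvalue equation against $uu_T^2\in W^{1,2}(X)$ gives
\begin{equation}\label{eq:trunc}
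3\int_{\{|u|<T\}}u^2\,\Gamma(u)\,d\fm+T^2\int_{\{|u|\ge T\}}\Gamma(u)\,d\fm=\lambda\int_Xv_T^2\,d\fm.
\end{equation}
Now $\Gamma(v_T)$ equals $4u^2\Gamma(u)$ on $\{|u|<T\}$ and $T^2\Gamma(u)$ elsewhere. Therefore
\[ \int_X\Gamma(v_T)\,d\fm\le\frac43\lambda\int_Xv_T^2\,d\fm. \]

Suppose that $u\notin L^4(X)$.
Then $\|v_T\|_{L^2}\to\infty$ as $T\to\infty$, while $\|v_T\|_{L^1}\le\|u\|_{L^2}^2$.
Hence the unit vectors $v_T/\|v_T\|_{L^2}$ converge weakly to $0$ in $L^2(X)$.
Take $\Lambda\in(\frac43\lambda,\lambda_\infty)$.
The spectral subspace of $[0,\Lambda]$ is finite-dimensional, so the projections of these vectors onto it tend to $0$.
Their energies thus have lower limit at least $\Lambda$, which is a contradiction.

Thus $u\in L^4(X)$. Since $u=\e^{\lambda}\sH_1u$, \eqref{eq:reverse} shows that $|\nabla u|\in L^4(X)$.
The second term in \eqref{eq:trunc} is at most $\int_{\{|u|\ge T\}}u^2\Gamma(u)\,d\fm$, which tends to $0$.
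Letting $T\to\infty$ gives \eqref{eq:quartic}.
\end{proof}

Let $w:=u^2\in L^2(X)$, and let $\nu$ be the spectral measure of $w$.

\begin{proposition}[Properties of $w$]\label{pr:w}
We have $w\in D(\Delta)$ and
\begin{equation}\label{eq:Gamma-w}
2\Gamma(u)=(\Delta+2\lambda)w,\qquad2\big(\Gamma(u)+\lambda w\big)=(\Delta+4\lambda)w.
\end{equation}
Moreover,
\begin{equation}\label{eq:first-moment}
\int_0^\infty(3s-4\lambda)\,\nu(ds)=0.
\end{equation}
In particular, $\nu((0,\infty))>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:L4}, $w\in W^{1,2}(X)$ with $\nabla w=2u\nabla u$.
For a bounded Lipschitz function $\phi$,
\[ \int_X\langle\nabla w,\nabla\phi\rangle\,d\fm
=2\int_X\big(\langle\nabla u,\nabla(u\phi)\rangle-\phi\,\Gamma(u)\big)\,d\fm
=2\int_X\big(\lambda w-\Gamma(u)\big)\phi\,d\fm. \]
Such $\phi$ are dense in $W^{1,2}(X)$, and $\lambda w-\Gamma(u)\in L^2(X)$.
Hence $w\in D(\Delta)$ and \eqref{eq:Gamma-w} holds.
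The identity \eqref{eq:quartic} can be written as $3\int_X\Gamma(w)\,d\fm=4\lambda\int_Xw^2\,d\fm$,
which is \eqref{eq:first-moment}. The last assertion follows since $\lambda>0$ and $w\ne0$.
\end{proof}

\section{Second step: A moment inequality}\label{sc:bochner}

\subsection{Testing the Bochner inequality against the gradient}

\begin{lemma}\label{lm:test}
Every $f\in\bbD_\infty(X)$ satisfies
\begin{multline}\label{eq:test}
\frac34\int_X|\nabla\Gamma(f)|^2\,d\fm+\frac1{N-1}\int_X\Big|\frac12\nabla\Gamma(f)-\Delta f\,\nabla f\Big|^2\,d\fm\\
\le-\int_X\Gamma(f)\langle\nabla f,\nabla\Delta f\rangle\,d\fm-K\int_X\Gamma(f)^2\,d\fm.
\end{multline}
\end{lemma}

\begin{proof}
Put $\xi:=\frac12\nabla\Gamma(f)=\Hess f(\nabla f,\cdot)$. We claim that
\begin{equation}\label{eq:algebra}
\Gamma(f)\big(|\Hess f|_{\HS}^2+R_N(f)\big)\ge|\xi|^2+\frac{|\xi-\Delta f\,\nabla f|^2}{N-1}
\qquad\fm\text{-almost everywhere}.
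\end{equation}
For $N=\infty$ this is the Cauchy--Schwarz inequality.
Let $N<\infty$. Both sides vanish where $\nabla f=0$.
Elsewhere put $e:=\nabla f/|\nabla f|$, and write $\Hess f(e,\cdot)=he+v$ with $v\perp e$.
Let $B$ be the restriction of $\Hess f$ to $e^\perp$, a space of dimension $n-1$. Then
\[ |\Hess f|_{\HS}^2=h^2+2|v|^2+|B|_{\HS}^2,\qquad\tr\Hess f=h+\tr B. \]
The Cauchy--Schwarz inequality gives $|B|_{\HS}^2+R_N(f)\ge(h-\Delta f)^2/(N-1)$.
On the other hand,
\[ |\xi|^2=\Gamma(f)(h^2+|v|^2),\qquad|\xi-\Delta f\,\nabla f|^2=\Gamma(f)\big((h-\Delta f)^2+|v|^2\big). \]
Since $1/(N-1)\le1$, the claim follows.

Now take $\phi=\Gamma(f)$ in \eqref{eq:bochner} and use \eqref{eq:algebra}.
The term $\frac12|\nabla\Gamma(f)|^2$ from the left-hand side and the term $|\xi|^2=\frac14|\nabla\Gamma(f)|^2$
from the right-hand side add up to the coefficient $\frac34$ in \eqref{eq:test}.
\end{proof}

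\begin{proposition}[Energy of $|\nabla u|^2$]\label{pr:key}
We have $\Gamma(u)\in W^{1,2}(X)$ and
\begin{equation}\label{eq:key}
3\int_X|\nabla\Gamma(u)|^2\,d\fm+\frac1{N-1}\int_X\big|\nabla\big(\Gamma(u)+\lambda w\big)\big|^2\,d\fm
\le4(\lambda-K)\int_X\Gamma(u)^2\,d\fm.
\end{equation}
\end{proposition}

\begin{proof}
For $\eta\in C_c^\infty((0,\infty))$ define $A_\eta f:=\int_0^\infty\eta(t)\sH_tf\,dt$.
Then $\Delta A_\eta f=-A_{\eta'}f$.
By \eqref{eq:reverse}, $A_\eta$ maps $L^\infty(X)$ into $\bbD_\infty(X)$, and
\[ \|A_\eta f\|_{L^4}+\big\||\nabla A_\eta f|\big\|_{L^4}\le C(K,\eta)\|f\|_{L^4}. \]
Choose $\eta$ with $\int_0^\infty\eta(t)\e^{-\lambda t}\,dt=1$, so that $A_\eta u=u$. Put
\[ u_j:=A_\eta\big(\max\{-j,\min\{u,j\}\}\big)\in\bbD_\infty(X). \]
The truncations converge to $u$ in $L^4(X)$ by Lemma~\ref{lm:L4}.
Hence $\nabla u_j$, $\Delta u_j$ and $\nabla\Delta u_j$ converge in $L^4$ to
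$\nabla u$, $-\lambda u$ and $-\lambda\nabla u$, respectively.

Apply Lemma~\ref{lm:test} to $u_j$.
The right-hand side of \eqref{eq:test} converges to $(\lambda-K)\int_X\Gamma(u)^2\,d\fm$.
Thus $\Gamma(u_j)$ is bounded in $W^{1,2}(X)$.
It converges to $\Gamma(u)$ in $L^2(X)$, so $\Gamma(u)\in W^{1,2}(X)$ and
$\nabla\Gamma(u_j)\to\nabla\Gamma(u)$ weakly in $L^2$.
Moreover, $\Delta u_j\nabla u_j\to-\frac\lambda2\nabla w$ strongly in $L^2$.
The weak lower semicontinuity of the norm now gives \eqref{eq:key}.
\end{proof}

\subsection{Locating the next eigenvalue}

\begin{proof}[Proof of Theorem~$\ref{th:window}$]
By \eqref{eq:Gamma-w}, the spectral measures of $2\Gamma(u)$ and $2(\Gamma(u)+\lambda w)$
are $(s-2\lambda)^2\nu(ds)$ and $(s-4\lambda)^2\nu(ds)$, respectively.
Proposition~\ref{pr:key} therefore says that $\nu$ has a finite third moment and that
\[ \int_0^\infty s\bigg(3(s-2\lambda)^2+\frac{(s-4\lambda)^2}{N-1}\bigg)\nu(ds)
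\le4(\lambda-K)\int_0^\infty(s-2\lambda)^2\,\nu(ds). \]
We have $(s-2\lambda)^2=s(s-\lambda)-\lambda(3s-4\lambda)$.
By \eqref{eq:first-moment}, the last integral thus equals $\int s(s-\lambda)\,d\nu$. Hence
\begin{equation}\label{eq:cubic}
\int_0^\infty s\,q(s)\,\nu(ds)\le0,
\end{equation}
where
\[ q(s):=3(s-2\lambda)^2+\frac{(s-4\lambda)^2}{N-1}-4(\lambda-K)(s-\lambda). \]
Since $\nu((0,\infty))>0$, the support of $\nu$ contains a point $\mu>0$ with $q(\mu)\le0$.
This point lies in the spectrum and satisfies \eqref{eq:window}.
Finally, $\lambda\ge K$ implies $q>0$ on $[0,\lambda]$, so $\mu>\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
Put $\lambda:=\lambda_k$.
If $\lambda=0$, then $K\le0$. Also $\lambda_{k+1}=0$, since otherwise $0$ would be a multiple eigenvalue.
So \eqref{eq:main} holds in this case.

Let $\lambda>0$. Since $\lambda\ge K$, we have $4\lambda-\frac32K\ge\frac52\lambda$.
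Thus \eqref{eq:main} is strict unless $\lambda_{k+1}\ge\frac52\lambda$, which we now assume.
Then $\lambda$ is an eigenvalue and $\lambda<\frac34\lambda_\infty$.
Theorem~\ref{th:window} with $N=\infty$ provides a point $\mu>\lambda$ of the spectrum, so $\mu\ge\lambda_{k+1}$.
For $N=\infty$ one checks that
\[ q(s)=(3s-4\lambda)(s-4\lambda)+4K(s-\lambda)
=\frac83(s-\lambda)\Big(s-4\lambda+\frac32K\Big)+\frac13(s-4\lambda)^2. \]
Hence $q(\mu)\le0$ gives
\[ \lambda_{k+1}\le\mu\le4\lambda-\frac32K-\frac{(\mu-4\lambda)^2}{8(\mu-\lambda)}, \]
which proves \eqref{eq:main}.

Suppose that equality holds. Then $\mu=4\lambda$ and $K=0$.
The spectrum is contained in $[0,\lambda]\cup[4\lambda,\infty)$.
On this set $sq(s)=s(3s-4\lambda)(s-4\lambda)$ is nonnegative, and it vanishes only at $0$ and $4\lambda$.
Let $u$ be any eigenfunction of eigenvalue $\lambda$.
By \eqref{eq:cubic}, the spectral measure of $w=u^2$ is concentrated on $\{0,4\lambda\}$.
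Therefore $(\Delta+4\lambda)w$ lies in the kernel of $\Delta$.
By \eqref{eq:Gamma-w}, $\Gamma(u)+\lambda u^2$ is constant.
\end{proof}

\section{Third step: Long needles and gaps in the spectrum}\label{sc:needle}

From now on $(X,d,\fm)$ is as in Theorem~\ref{th:growth}, and $b:=\sqrt{\lambda_1}$.
If $b=0$, then $\lambda_k=0$ for all $k$ and there is nothing to prove. So we assume $b>0$.

The next lemma says that there is a decomposition whose needles typically have length at least of order $1/b$.
The argument is the one used in \cite{Kl} to derive the inequalities of Buser--Ledoux and E.~Milman \cite{Mi}.

\begin{lemma}[Long needles]\label{lm:long}
There is a needle decomposition such that $M_\alpha:=\sup h_\alpha$ satisfies
\[ \int_QM_\alpha\,\fq(d\alpha)\le3b. \]
\end{lemma}

\begin{proof}
By \eqref{eq:cheeger} there is a set $S$ with $0<\fm(S)\le1/2$ and $\fm^+(S)\le3b\,\fm(S)$.
Take a needle decomposition for $S$.
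The $\varepsilon$-neighborhood of $S$ in $X$ contains the $\varepsilon$-neighborhood of $S\cap X_\alpha$ in $X_\alpha$.
Fatou's lemma, \eqref{eq:bobkov} and $\fm_\alpha(S)=\fm(S)$ therefore give
\[ \fm^+(S)\ge\int_Q\fm_\alpha^+(S\cap X_\alpha)\,\fq(d\alpha)\ge\fm(S)\int_QM_\alpha\,\fq(d\alpha).\qedhere \]
\end{proof}

Let $r$ be the guiding function of this decomposition.
We use $\e^{i\omega r}$ as an approximate eigenfunction.
The error is small only in an $L^1$-sense, and we turn this into spectral information by means of the resolvent,
following an idea of Charalambous--Lu \cite{CL}.

\begin{proposition}\label{pr:gap}
For every $\omega>0$ the spectrum contains a point $s$ with $(\sqrt s-\omega)^2\le18\,b\,\omega$.
\end{proposition}

\begin{proof}
A log-concave density is unimodal, so $h_\alpha$ has total variation $2M_\alpha$ on $\R$.
We integrate by parts on each needle and use \eqref{eq:along} and Lemma~\ref{lm:long}.
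This gives
\begin{equation}\label{eq:div}
\bigg|\int_X\langle\nabla r,\nabla\phi\rangle\,d\fm\bigg|\le6b\,\|\phi\|_{L^\infty}
\end{equation}
for every bounded complex-valued Lipschitz function $\phi$. Here $\langle\cdot,\cdot\rangle$ is extended bilinearly.

Put $f:=\e^{i\omega r}$ and $g:=f-2\omega^2(\omega^2-\Delta)^{-1}f$.
The resolvent is the Laplace transform of the heat semigroup, so $g$ is Lipschitz and $|g|\le3$.
Let $\nu$ be the spectral measure of $f$, which is a probability measure. Since $|\nabla r|=1$,
\[ \int_0^\infty\frac{(s-\omega^2)^2}{s+\omega^2}\,\nu(ds)
=\int_X\big(\langle\nabla f,\nabla\bar g\rangle-\omega^2f\bar g\big)\,d\fm
=i\omega\int_X\langle\nabla r,\nabla(f\bar g)\rangle\,d\fm. \]
By \eqref{eq:div}, this is at most $18\,b\,\omega$.
The claim follows because $(s-\omega^2)^2/(s+\omega^2)\ge(\sqrt s-\omega)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:growth}${\rm(ii)}]
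Take $\omega:=(\sqrt{\lambda_k}+\sqrt{\lambda_{k+1}})/2$.
By Theorem~\ref{th:main}, $\omega\le\frac32\sqrt{\lambda_k}$.
There is no spectrum in $(\lambda_k,\lambda_{k+1})$, so Proposition~\ref{pr:gap} yields
\[ \big(\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\big)^2\le72\,b\,\omega\le108\sqrt{\lambda_1\lambda_k}.\qedhere \]
\end{proof}

\section{Final step and some remarks}\label{sc:final}

It remains to prove Theorem~\ref{th:growth}(i).
Higher eigenfunctions may live on a set of very small measure, which the long needles of Lemma~\ref{lm:long} could miss.
We therefore construct two further decompositions such that almost \emph{every} point lies on a long needle of one of them.
Put $L:=1/(96b)$.

\begin{lemma}[Two distant sets]\label{lm:two}
There are closed sets $A_1,A_2\subset X$ with $\fm(A_1),\fm(A_2)\ge3/16$ and $d(A_1,A_2)\ge2L$.
\end{lemma}

\begin{proof}
Consider the decomposition in Lemma~\ref{lm:long}, and let $t_0$ be a median of its guiding function $r$.
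The needles with $M_\alpha\le6b$ have $\fq$-measure at least $1/2$.
On each of them, the set $\{|r-t_0|<2L\}$ has $\fm_\alpha$-measure at most $24bL=1/4$.
Hence $\fm(\{|r-t_0|\ge2L\})\ge3/8$.
After replacing $r$ by $-r$ if necessary, we can take $A_1:=\{r\ge t_0+2L\}$ and $A_2:=\{r\le t_0\}$.
\end{proof}

For $i=1,2$ put $B_i:=\{x\in X\mid d(x,A_i)\ge L\}$. Then $B_1\cup B_2=X$.
Let $r_i$ be the guiding function of a needle decomposition for $A_i$.
The next estimate is in the spirit of the Logvinenko--Sereda inequality.

\begin{lemma}[Periodic slabs see $B_i$]\label{lm:slab}
Let $0<\ell\le L$ and $0<\theta\le1$.
Let $T\subset\R$ be an $\ell$-periodic Borel set which has measure $\theta\ell$ in each period.
Then, for $i=1,2$ and all $f\in W^{1,2}(X)$,
\[ \int_{B_i}f^2\,d\fm\le\frac{44}\theta\int_{\{r_i\in T\}}f^2\,d\fm+44\,\ell^2\int_X\Gamma(f)\,d\fm. \]
\end{lemma}

\begin{proof}
By density we may assume that $f$ is Lipschitz.
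Fix a needle of the decomposition for $A_i$, with density $h$, and a point $x\in B_i$ on it with $h(x)>0$.
On this needle $A_i$ has mass at least $3/16$ and does not meet $(x-L,x+L)$.
So one of the half-lines $[x+L,\infty)$ and $(-\infty,x-L]$ has mass at least $3/32$.
Suppose that it is the first; the other case is symmetric.

For $0\le\tau\le L$, log-concavity gives $h(z+\tau)\le h(z)h(x+\tau)/h(x)$ for all $z\ge x$.
Integrating in $z$, we find $h(x+\tau)/h(x)\ge3/32>1/11$.
Thus there is an interval $I_x$ of length $\ell$, with endpoint $x$, on which $h\ge h(x)/11$.

For $y\in I_x$ we have $f(x)^2\le2f(y)^2+2\ell\int_{I_x}(f')^2\,dt$.
Averaging over $y\in I_x\cap T$ and multiplying by $h(x)$, we obtain
\[ f(x)^2h(x)\le\frac{22}{\theta\ell}\int_{[x-\ell,x+\ell]\cap T}f^2h\,dt+22\,\ell\int_{x-\ell}^{x+\ell}(f')^2h\,dt. \]
Now integrate over the points $x\in B_i$ of the needle and then over the needles, and use \eqref{eq:along}.
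\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:growth}${\rm(i)}]
Put $a:=\sqrt{2\lambda_l}$. Choose a subspace $E\subset W^{1,2}(X)$ of dimension $l+1$ on which
$\int_X\Gamma(f)\,d\fm\le a^2\|f\|_{L^2}^2$.
Diagonalize the quadratic form $\int_{B_1}f^2\,d\fm$ on $E$ with respect to the $L^2$ inner product.
Since $B_1\cup B_2=X$, we find $i\in\{1,2\}$ and a subspace $E'\subset E$ of dimension $D\ge(l+1)/2$ such that
\[ \int_{B_i}f^2\,d\fm\ge\frac12\|f\|_{L^2}^2\qquad\text{for all }f\in E'. \]

Put $\ell:=1/(96a)\le L$ and $R:=\lceil4(k+1)/(l+1)\rceil\le5k/l$.
For $1\le j\le R$ let
\[ S_j:=\big((j-1)\ell/R,\ j\ell/R\big)+\ell\mathbb Z, \]
and let $T_j$ be the union of the middle halves of the intervals forming $S_j$.
Choose functions $\psi_j:\R\to[0,1]$ which are $(4R/\ell)$-Lipschitz, equal to $1$ on $T_j$, and equal to $0$ outside $S_j$.
Define $U_jf:=\psi_j(r_i)f$ for $f\in E'$.
We apply Lemma~\ref{lm:slab} with $\theta=1/(2R)$. Since $44\ell^2a^2<1/200$, it gives
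\begin{equation}\label{eq:lower}
\|U_jf\|_{L^2}^2\ge\frac1{180R}\|f\|_{L^2}^2\qquad\text{for all }f\in E',\ 1\le j\le R.
\end{equation}

Next consider the nonnegative quadratic forms $\mathcal Q_j(f):=\int_X\Gamma(U_jf)\,d\fm$ on $E'$.
The sets $S_j$ are disjoint, so
\[ \sum_{j=1}^R\mathcal Q_j(f)\le\bigg(2a^2+\frac{32R^2}{\ell^2}\bigg)\|f\|_{L^2}^2
\le3\cdot10^5R^2a^2\,\|f\|_{L^2}^2. \]
The forms $\mathcal Q_1,\dots,\mathcal Q_R$ have $RD$ eigenvalues in total,
and their sum is at most $3\cdot10^5R^2a^2D$.
Hence at least $RD/2$ of them are at most $6\cdot10^5Ra^2$.
Let $E_j\subset E'$ be the span of the corresponding eigenvectors of $\mathcal Q_j$.
By \eqref{eq:lower}, $U_j$ is injective and
\[ \int_X\Gamma(U_jf)\,d\fm\le180\cdot6\cdot10^5R^2a^2\,\|U_jf\|_{L^2}^2\qquad\text{for all }f\in E_j. \]

By locality, the spaces $U_jE_j$ are mutually orthogonal both in $L^2(X)$ and for the Dirichlet form.
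Their sum has dimension at least $RD/2\ge R(l+1)/4\ge k+1$.
The min-max principle gives
\[ \lambda_k\le1.08\cdot10^8R^2a^2\le10^{10}\,(k/l)^2\lambda_l.\qedhere \]
\end{proof}

We end with comments on sharpness and on what remains open.

\begin{remark}\label{rm:final}
(a) The box $[0,\pi]\times[0,\varepsilon]^{n-1}$ has $\lambda_2=4\lambda_1$ for small $\varepsilon$.
The product of a circle with a sufficiently small flat torus has $\lambda_3=4\lambda_2$.
So the constant $4$ is attained in every dimension.
For the coefficient of $K$, consider $[-\pi/2,\pi/2]$ with the weight $\e^{-Kx^2/2}$, which is an $\RCD(K,\infty)$-space.
Differentiating the eigenvalue equation shows that $\lambda_j$, $j\ge1$, is the $j$-th Dirichlet eigenvalue of
$-\frac{d^2}{dx^2}+\frac{K^2x^2}4+\frac K2$.
Hence $\lambda_j=j^2+\frac K2+O(K^2)$, and $\lambda_2=4\lambda_1-\frac32K+O(K^2)$ as $K\to0$.
So $3/2$ cannot be improved for either sign of $K$.

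(b) On the unit sphere $\mathbb S^N$ we have $K=N-1$.
For $\lambda=N$, the solutions of \eqref{eq:window} form the interval $[\frac{2N(3N-1)}{3N-2},\,2(N+1)]$.
Its right endpoint is the only eigenvalue it contains.
For $N=\infty$ and $\lambda=K+\varepsilon$ with $0\le\varepsilon\le K$,
Theorem~\ref{th:window} gives an eigenvalue within $O(\sqrt{K\varepsilon})$ of $2\lambda$.
For this multiple of $\lambda$, it removes the loss in the exponent in \cite{BF},
where the bound is $O(\varepsilon^{1/2-\theta})$ for every $\theta>0$.

(c) In the equality case of Theorem~\ref{th:main}, normalize $u$ so that $|\nabla u|^2=\lambda_k(1-u^2)$.
By the chain rule, the $j$-th Chebyshev polynomial of $u$ is then an eigenfunction of eigenvalue $j^2\lambda_k$.
Thus the spectrum of $X$ contains that of an interval,
just as it contains that of the Gaussian line when $\lambda_1=K>0$.
We have not classified these spaces up to isometry.

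(d) Theorems~\ref{th:main} and \ref{th:window} need no hypothesis on needles,
whereas our proof of Theorem~\ref{th:growth} does.
We made no attempt to optimize the constants in Theorem~\ref{th:growth},
and we do not know whether the exponent $1/4$ in (ii) is optimal.
It is natural to ask whether every $\RCD(0,\infty)$-space of finite measure satisfies
\[ \sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+\sqrt{\lambda_l}\qquad\text{for all }k,l\ge1. \]
This is an equality for the interval.
Theorem~\ref{th:main} proves it for $k=l=1$, and Theorem~\ref{th:growth}(i) proves it up to a universal factor.
We have not been able to prove it in general.
\end{remark}

\end{document}
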